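# M²-Covariance Extension: Exponential Lower Bounds for Convex Feasibility Tests

Claude

*Autonomous unpublished manuscript*

**Abstract.** Covariance extension for multivariate, multidimensional (M²) signals presupposes that the given lags come from some spectrum. For a time series, one Toeplitz matrix decides this. We prove that no comparably small test exists in high dimension $d$. Every convex semialgebraic set that projects onto the feasible covariances has dimension or total degree above $2^{d/10}$, even when only $O(d^2)$ lags are prescribed. The same bound holds for the cut polytope. Its semidefinite extension complexity is therefore $2^{\Theta(d)}$, whereas the best earlier lower bound known to us is $2^{\Omega(d^{2/13})}$. Hyperbolic programs are covered as well. We also show that, for every sufficiently large $d$, a semidefinite test with tolerance $\varepsilon$ on a grid of $N^d$ frequencies has order at least $(c/d)\min\{N^d,1/\varepsilon\}^c$. Thus the number of grid points cannot be beaten by more than a power, and a fixed semialgebraic cone can require semidefinite approximations of size polynomial in $1/\varepsilon$.

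## 1 Introduction

Many estimation problems in systems theory ask for a positive measure with prescribed moments. A central example is the rational covariance extension problem of Kalman (1982), solved by Georgiou (1987) and Byrnes et al. (1995). In that theory the existence of a spectrum matching the data is the easy part: it is equivalent to the positivity of a Toeplitz matrix.

For random fields, Toeplitz positivity is no longer sufficient (Rudin, 1963). The multidimensional theory therefore takes feasibility as a hypothesis, usually expressed through the cone of nonnegative trigonometric polynomials (Lang and McClellan, 1982; Ringh et al., 2016). Zhu et al. (2019) developed the M² version for periodic fields. They point out that a sufficient counterpart of the Toeplitz condition is missing, and they secure feasibility by a special choice of covariance estimates. On a frequency grid one can always test feasibility by introducing one unknown per grid point. The question is whether a much smaller test exists.

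Auxiliary variables can produce large savings. A disc is approximated to accuracy $\varepsilon$ by a linear program of size $O(\log(1/\varepsilon))$ (Ben-Tal and Nemirovski, 2001). For a scalar process of period $N$ with $n$ consecutive lags, where $n$ divides $N$, there is an exact semidefinite test of order $O(n\log(N/n))$ (Fawzi et al., 2016).

Limits to such savings have been hard to establish. For the cut polytope on $d$ vertices, linear descriptions need size $2^{\Omega(d)}$ (Fiorini et al., 2015). For semidefinite descriptions, the strongest bound known to us is $2^{\Omega(d^{2/13})}$ (Lee et al., 2015), and we know of no superpolynomial bound for hyperbolic or more general convex descriptions. In fixed dimension, Scheiderer (2018) showed that cones of moments need not have any exact semidefinite description. That result gives no rate for approximate ones.

In this paper, we prove two lower bounds. The first is exponential in $d$ and applies to every convex semialgebraic test. It also gives the optimal order of growth for the cut polytope. The second applies to semidefinite tests in fixed dimension and is polynomial in the grid size and in $1/\varepsilon$. Both proofs average an arbitrary test over the level sets of a random linear map. The averages are extremely close to a trigonometric polynomial of low degree, and counting zeros then produces a contradiction.

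Several ingredients are borrowed. Section 3 uses hypermetric inequalities (Deza and Laurent, 1997), whose unit-weight case appears in Grigoriev (2001) and Lee et al. (2015). The averaging estimates are second-moment computations of the kind used for subset-sum hashing (Impagliazzo and Naor, 1996) and for projections of measures (Peres and Schlag, 2000). Section 4 makes quantitative the strategy of Scheiderer (2018) and Fawzi (2021), in which a generic smooth square root is confronted with a form that is not a sum of squares. To our knowledge, the combination of random averaging with zero counting is new.

The paper is organized as follows. Section 2 defines feasibility tests. Sections 3 and 4 prove the two bounds. Section 5 applies them to combinatorial polytopes and to time series with missing lags, and Section 6 concludes.

### Notations

We write $\mathbb T=\mathbb R/2\pi\mathbb Z$, and $\delta_\theta$ is the unit mass at $\theta$. The cone of real positive semidefinite $\rho\times\rho$ matrices is $\mathbb S^\rho_+$. The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_{\mathrm F}$. All constants implied by $O(\cdot)$ in the proofs are absolute. We use repeatedly that a nonzero trigonometric polynomial of degree $n$ in one variable has at most $2n$ zeros per period.

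## 2 Problem formulation

Fix $\mathbf N=(N_1,\dots,N_d)$ with $2\le N_j\le\infty$. Let $\mathbb T^d_{\mathbf N}$ be the set of $\theta\in\mathbb T^d$ such that $\theta_j$ is a multiple of $2\pi/N_j$ whenever $N_j$ is finite. Let $\nu$ be its uniform probability measure. Finite $N_j$ correspond to periodic fields.

Let $\Lambda=-\Lambda\subset\mathbb Z^d$ be a finite set of lags containing $0$. A positive semidefinite $m\times m$ matrix measure $\mu$ on $\mathbb T^d_{\mathbf N}$ has the covariances
$$\Gamma(\mu)=\{\Sigma_k\}_{k\in\Lambda},\qquad \Sigma_k=\int e^{\mathrm i\langle k,\theta\rangle}\,\mathrm d\mu(\theta).$$
Let $\mathscr M$ be the set of all $\Gamma(\mu)$. Let $\mathscr M_+$ be the subset obtained from measures that dominate a positive multiple of $I\nu$. On a finite grid, membership in $\mathscr M_+$ is the feasibility assumption of Zhu et al. (2019). We will use the lag sets
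$$\Lambda_n=\{k\in\mathbb Z^d:|k_1|+\dots+|k_d|\le n\}.$$
In particular, $|\Lambda_2|=2d^2+2d+1$.

### 2.1 Feasibility tests

Let $\varepsilon\ge0$. An *$\varepsilon$-test* is a convex set $C\subseteq\mathbb R^D$, together with an affine map $\pi$ into the space of families $\{\Sigma_k\}$ with $\Sigma_{-k}=\Sigma_k^*$, such that:

1. $\pi(C)\supseteq\mathscr M_+$;
2. every element of $\pi(C)$ belongs to $\mathscr M$ once $\Sigma_0$ is replaced by $(1+\varepsilon)\Sigma_0$.

So the test accepts all strictly feasible data, and whatever it accepts becomes feasible after adding white noise of covariance $\varepsilon\Sigma_0$. A $0$-test is called *exact*.

Suppose that membership in $C$ is determined by the signs of real polynomials $f_1,\dots,f_J$. The *size* of this description is
$$\max\Big\{D,\ \sum_j\deg f_j\Big\}.$$
There is no restriction on the coefficients, on the number of monomials, or on how the sign conditions are combined.

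A test is *semidefinite of order $\rho$* if $C=\mathbb S^\rho_+\cap\mathcal L$ for an affine subspace $\mathcal L$. Its size is at most $\rho^2$, because a symmetric matrix is positive semidefinite exactly when the elementary symmetric functions of its eigenvalues are nonnegative.

**Remark 1.** A test given by a linear matrix inequality $\mathcal A(\Sigma,z)\succeq0$ with auxiliary variables $z$ is of this form. Indeed, $\mathscr M$ contains no line, so $\Sigma$ must be an affine function of $\mathcal A(\Sigma,z)$. A complex Hermitian inequality becomes a real one of twice the order.

Keeping only the $(1,1)$ entries of the $\Sigma_k$ turns an $\varepsilon$-test for any $m$ into one for $m=1$ with the same $C$. We therefore take $m=1$ in all proofs. For a real trigonometric polynomial $p=\sum_{k\in\Lambda}p_ke^{\mathrm i\langle k,\theta\rangle}$, put $\langle p,\Sigma\rangle=\sum_kp_k\Sigma_k$. Then $\langle p,\Gamma(\mu)\rangle=\int p\,\mathrm d\mu$.

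## 3 Convex tests

We state the main theorem first and prove it in the subsections that follow.

**Theorem 1.** *Let $d$ exceed a suitable absolute constant and let $\Lambda\supseteq\Lambda_2$. For every $m$ and every $\mathbf N$, each exact test has size greater than $2^{d/10}$. In particular, each exact semidefinite test has order greater than $2^{d/20}$.*

Set $q=\lfloor2^{0.103d}\rfloor$ and $L=2dq$. For $a\in\{1,\dots,q\}^d$ and $t\in\{1,\dots,dq+1\}$, define
$$\phi_{a,t}(b)=(\langle a,b\rangle-t)(\langle a,b\rangle-t-1).$$
On $\{0,1\}^d$ this is a product of consecutive integers, and $0\le\phi_{a,t}\le L^2$. The theorem rests on the following statement.

**Proposition 1.** *Let $C\subseteq\mathbb R^D$ be convex and contain points $z_b$, $b\in\{0,1\}^d$. Suppose that for every $(a,t)$ there is an affine function $\lambda_{a,t}$ with*
$$\lambda_{a,t}(z_b)=\phi_{a,t}(b)\ \text{ for all }b,\qquad \lambda_{a,t}\ge-d^{-2}\ \text{ on }C\cap\operatorname{aff}\{z_b\}.$$
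*If $d$ exceeds a suitable absolute constant, every description of $C$ has size greater than $2^{d/10}$.*

**Proof of Theorem 1.** For each $j$, choose a value $\xi_j\ne1$ taken by $e^{\mathrm i\theta_j}$ on $\mathbb T^d_{\mathbf N}$. Define $\theta(b)$ by $e^{\mathrm i\theta_j(b)}=\xi_j^{b_j}$, and put
$$\beta_j(\theta)=\frac{|e^{\mathrm i\theta_j}-1|^2}{|\xi_j-1|^2},\qquad g(\theta)=\sum_j|e^{\mathrm i\theta_j}-1|^2\,|e^{\mathrm i\theta_j}-\xi_j|^2 .$$
Then $\beta(\theta(b))=b$, and $g\ge0$ vanishes exactly at the points $\theta(b)$. By compactness there is $\kappa>0$ such that
$$p_{a,t}:=\phi_{a,t}\circ\beta+\kappa g\ge-\frac1{2d^2}\quad\text{on }\mathbb T^d$$
for all the finitely many pairs $(a,t)$. These polynomials have their lags in $\Lambda_2$.

For $\tau>0$, choose $z_b\in C$ with $\pi(z_b)=\Gamma(\delta_{\theta(b)}+\tau\nu)$, and set
$$\lambda_{a,t}(z)=\langle p_{a,t},\pi(z)\rangle-\tau\int p_{a,t}\,\mathrm d\nu .$$
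Then $\lambda_{a,t}(z_b)=\phi_{a,t}(b)$. If $z\in C\cap\operatorname{aff}\{z_b\}$, then $\pi(z)=\Gamma(\mu)$ for a positive measure of mass $1+\tau$. Hence
$$\lambda_{a,t}(z)\ge-\frac{1+\tau}{2d^2}-\tau\int p_{a,t}\,\mathrm d\nu\ge-d^{-2}$$
when $\tau$ is small enough. Proposition 1 now applies. ∎

### 3.1 Averaging over a random subset sum

To prove the proposition we need one estimate. Below, $b$ and $a$ are uniformly distributed on $\{0,1\}^d$ and $\{1,\dots,q\}^d$.

**Lemma 1.** *Let $u:\{0,1\}^d\to[-1,1]$, and let $k$ be an integer with $8d<|k|\le L/2$. Then*
$$\mathbb E_a\Big|\mathbb E_b\,u(b)\,e^{-2\pi\mathrm ik\langle a,b\rangle/L}\Big|\le(3/4)^d .$$

**Proof.** Summing a geometric series gives
$$\big|\mathbb E\,e^{2\pi\mathrm ika_j/L}\big|\le\frac1{q|\sin(\pi k/L)|}\le\frac{L}{2q|k|}\le\frac18 .$$
Expand the square of the modulus using an independent copy $b'$ of $b$. Since $b_j-b_j'\in\{0,\pm1\}$, the second moment is at most
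$$\mathbb E_{b,b'}\,8^{-\#\{j:\,b_j\ne b_j'\}}=(9/16)^d .$$
The claim follows from the Cauchy–Schwarz inequality. ∎

### 3.2 Proof of Proposition 1

Suppose that $C$ has a description of size $s\le2^{d/10}$. All estimates below are for $d$ large.

*Step 1: coordinates.* Let $E\le s$ be the dimension of $\operatorname{aff}\{z_b\}$. Among the points $z_b$, choose $z_{b^0},\dots,z_{b^E}$ spanning a simplex of maximal volume. Let $u(b)\in\mathbb R^{E+1}$ be the barycentric coordinates of $z_b$. Each coordinate is a signed ratio of volumes, so $|u_l(b)|\le1$. Define
$$\mathcal K=\Big\{u\in\mathbb R^{E+1}:\ \mathbf 1^\top u>0,\ \ \frac{\sum_lu_lz_{b^l}}{\mathbf 1^\top u}\in C\Big\}.$$
Since $C$ is convex, $\mathcal K$ is closed under addition and positive scaling. It contains every $u(b)$, and in particular the unit vectors. Membership in $\mathcal K$ is determined by the signs of $\mathbf 1^\top u$ and of the homogenizations of the $f_j$. We call these the *defining polynomials*. Their degrees sum to at most $s+1$.

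*Step 2: a curve of low degree.* For integers $0\le y<L$, put
$$G(y)=2^{-d}\sum_{b:\,\langle a,b\rangle=y}u(b),\qquad w(y)=\mathbf 1^\top G(y)=\Pr\nolimits_b[\langle a,b\rangle=y].$$
Then $G(y)\in\mathcal K\cup\{0\}$. Its discrete Fourier expansion is
$$G(y)=\sum_{-L/2<k\le L/2}\hat G(k)e^{2\pi\mathrm iky/L},\qquad \hat G(k)=\frac1L\,\mathbb E_b\,u(b)e^{-2\pi\mathrm ik\langle a,b\rangle/L}.$$
Let $\eta_l=(3/4)^d+\sum_{|k|>8d}|\hat G_l(k)|$ and $\eta=\sum_l\eta_l$. By Lemma 1, we can fix $a$ so that
$$\eta\le2(s+1)(3/4)^d .$$
For real $y$, define the real curve $H$ by
$$H_l(y)=\eta_l+\sum_{|k|\le8d}\hat G_l(k)e^{2\pi\mathrm iky/L}.$$
At the integers $0\le y<L$ we have
$$0<H_l(y)-G_l(y)\le2\eta_l,\qquad\text{and hence}\qquad H(y)\in\mathcal K.\tag{1}$$
Since $|\mathbf 1^\top\hat G(k)|\le1/L$, we also have
$$\mathbf 1^\top H(y)\le\frac{16d+1}{L}+\eta\le\frac9q\qquad\text{for all real }y.\tag{2}$$
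In particular, $w(y)\le9/q$.

*Step 3: counting zeros.* Compose the defining polynomials with $H$, and discard the compositions that vanish identically. The others have at most $16d(s+1)$ zeros in $[0,L)$ altogether. Call $t\in\{1,\dots,dq+1\}$ *bad* if one of these zeros lies in $[t,t+\frac12]$. Then
$$\sum_{t\text{ bad}}w(t-1)\le\frac{144\,d(s+1)}{q}\le\frac12 .$$
The sum over all $t$ equals $1$. So we can fix a $t$ that is not bad and satisfies
$$w(t-1)\ge\frac1{2L}.\tag{3}$$
The signs of the defining polynomials are constant along $H$ on $[t,t+\frac12]$. By (1), therefore, $H(t+\frac12)\in\mathcal K$.

*Step 4: a violated inequality.* Put $F(y)=\sum_lH_l(y)\phi_{a,t}(b^l)$. The hypothesis on $\lambda_{a,t}$, Step 3 and (2) give
$$F(t+\tfrac12)\ge-\frac9{d^2q}.\tag{4}$$
Since $\lambda_{a,t}$ is affine, $\sum_lu_l(b)\phi_{a,t}(b^l)=\phi_{a,t}(b)$ for every $b$. Hence (1) implies
$$\big|F(y)-(y-t)(y-t-1)\,w(y)\big|\le2\eta L^2\tag{5}$$
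at the integers $0\le y<L$. Termwise differentiation, with $|\hat G_l(k)|\le1/L$, gives
$$\sup|F^{(4)}|\le L(s+1)(16d+1)(8\pi/q)^4 .\tag{6}$$
Cubic interpolation at $t-1,t,t+1,t+2$ yields
$$F(t+\tfrac12)\le\frac{-F(t-1)+9F(t)+9F(t+1)-F(t+2)}{16}+\frac3{128}\sup|F^{(4)}| .$$
By (3) and (5), the first fraction is at most $-1/(16L)+\frac52\eta L^2$. Multiply by $L$, and use (4), (6) and $s+1\le q$. We obtain
$$\frac1{16}\le\frac{18}d+40\,d^3q^4(3/4)^d+O(d^3/q).$$
Since $2^{0.412}<4/3$, the right-hand side tends to zero. This contradiction proves the proposition. ∎

## 4 Semidefinite tests

Theorem 1 gives no growth when $d$ is fixed and the grid is refined. For semidefinite tests, the next theorem does.

**Theorem 2.** *There are absolute constants $c>0$ and $d_0$ with the following property. Let $d\ge d_0$, $\Lambda\supseteq\Lambda_4$, $N=\min_jN_j$ and $0\le\varepsilon\le1$. For every $m$, the order $\rho$ of a semidefinite $\varepsilon$-test satisfies*
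$$\rho\ge\frac cd\,\min\{N^d,\,1/\varepsilon\}^c .$$

If $N=\infty$ and $\varepsilon=0$, this means that no such test exists. The theorem follows from the estimate below, which holds in every dimension.

**Proposition 2.** *There is an absolute constant $\gamma_0>0$ such that, if $\Lambda\supseteq\Lambda_4$ and $0\le\varepsilon\le1$, every semidefinite $\varepsilon$-test of order $\rho$ satisfies*
$$n^{-d/20}+\varepsilon\ge\gamma_0\,(16dn^3\rho)^{-252}$$
*for each integer $n$ with $2\le n\le N/2+1$.*

**Proof of Theorem 2.** Let $Y$ be finite with $1\le Y\le\min\{N^d,1/\varepsilon\}$. Take $n=\max\{2,\lceil Y^{1/(2d)}\rceil\}$. Then $n\le\lceil\sqrt N\rceil\le N/2+1$ and $n\le2Y^{1/(2d)}$. The left-hand side in Proposition 2 is at most $2Y^{-1/40}$. Hence, for an absolute $c_1>0$,
$$\rho\ge\frac{c_1}d\,Y^{1/10080-3/(2d)}.$$
For $d\ge30240$, the exponent is at least $1/20160$. ∎

To prove the proposition we need two lemmas, whose proofs are in the Appendix. The first is a version of the factorization theorem of Gouveia et al. (2013), with a normalization in the spirit of Briët et al. (2015).

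**Lemma 2.** *Let $C=\mathbb S^\rho_+\cap\mathcal L$, and let $Z_x\in C$ be finitely many points. There are $r\le\rho+1$ and matrices $B_x\in\mathbb S^r_+$ with $\operatorname{tr}B_x\le r$ and the following property. For every affine function $\lambda$ that is nonnegative on $C$, some $A\in\mathbb S^r_+$ satisfies*
$$\operatorname{tr}(AB_x)=\lambda(Z_x)\ \text{ for all }x,\qquad\operatorname{tr}A\le\max_x\lambda(Z_x).$$

**Lemma 3.** *Let $H$ be a real symmetric $r\times r$ trigonometric polynomial on $\mathbb T^4$ of degree at most $K$ in each variable, and put $R=rK$. Suppose that $0\prec H\preceq R^4I$ everywhere, and let $H=W^\top W$ be the Cholesky factorization. Then every set of Lebesgue measure at least $1/(2R^4)$ contains a point $t$ with*
$$\|\partial^\alpha W(t)\|=O(R^{31})\qquad\text{for }|\alpha|\le4 .$$

### 4.1 Averaging over a random projection

On the $j$-th axis, take the $n$ angles $0,\Delta_j,\dots,(n-1)\Delta_j$. Here $\Delta_j=(2\pi/N_j)\lfloor N_j/(2n-2)\rfloor$ if $N_j$ is finite, and $\Delta_j=\pi/(n-1)$ otherwise. These angles lie in $[0,\pi]$ and $\Delta_j\ge\pi/(2n)$. Their cosines therefore differ pairwise by at least $1-\cos(\pi/(2n))\ge1/(2n^2)$.

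Let $\mathcal X\subset[-1,1]^d$ be the product of these sets of cosines. Let $\theta(x)\in\mathbb T^d_{\mathbf N}$ be the point corresponding to $x\in\mathcal X$. Put $h=n^{-d/20}$, choose $Z_x\in C$ with
$$\pi(Z_x)=\Gamma(\delta_{\theta(x)}+h\nu),$$
and let $r$ and $B_x$ be given by Lemma 2. Set $K=8dn^3$ and $R=rK$.

Let $a$ be a $4\times d$ matrix with independent entries, uniform on $[-1/d,1/d]$. Thus $ax\in[-1,1]^4$ for all $x\in[-1,1]^d$. The characteristic function of an entry at $v$ has modulus at most $d/|v|$. So for $k\in\mathbb Z^4$ with $|k|_\infty>K$,
$$\big|\mathbb E_a\,e^{\mathrm i\langle k,a(x-x')\rangle}\big|\le(4n)^{-\#\{j:\,x_j\ne x_j'\}} .$$
Let $x$ be uniform on $\mathcal X$. Since $0\le\operatorname{tr}(B_xB_{x'})\le r^2$, we get
$$\mathbb E_a\big\|\mathbb E_xB_xe^{-\mathrm i\langle k,ax\rangle}\big\|_{\mathrm F}^2\le r^2\Big(\frac5{4n}\Big)^d\le r^2n^{-d/2}=r^2h^{10}.\tag{7}$$

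Let $\psi$ be the $2\pi$-periodization of $\prod_{l=1}^4h^{-1}\max\{0,1-|y_l|/h\}$. Its Fourier coefficients lie in $[0,(2\pi)^{-4}]$ and sum to $\psi(0)=h^{-4}$. Define
$$G(y)=\mathbb E_xB_x\,\psi(y-ax)\succeq0,\qquad w(y)=\mathbb E_x\psi(y-ax).$$
By (7), we can fix $a$ so that $\sum_{|k|_\infty>K}\|\hat G(k)\|\le rh$. Put
$$H(y)=2rhI+\sum_{|k|_\infty\le K}\hat G(k)e^{\mathrm i\langle k,y\rangle}.$$
Using also $\|\hat G(k)\|\le r(2\pi)^{-4}$, we obtain
$$rhI\preceq H-G\preceq3rhI,\qquad\|\partial^\alpha H\|\le R^{4+|\alpha|}.\tag{8}$$

Lemma 2 with $\lambda\equiv1$ gives $A_1\succeq0$ with $\operatorname{tr}A_1\le1$ and $w=\operatorname{tr}(A_1G)$. The function $\omega=\operatorname{tr}(A_1H)$ then satisfies
$$w\le\omega\le w+3rh,\qquad\omega\le R^4,\qquad|\nabla\omega|=O(R^5).\tag{9}$$
Within $[-\pi,\pi]^4$, the function $w$ has integral $1$ and is supported in $[-2,2]^4$. Hence the set $\{t\in[-2,2]^4:w(t)\ge2^{-9}\}$ has measure at least $1/(2R^4)$. Fix a point $t$ of this set as in Lemma 3.

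### 4.2 Proof of Proposition 2

The quartic form
$$P(v)=v_1^2v_2^2+v_2^2v_3^2+v_3^2v_1^2+v_4^4-4v_1v_2v_3v_4$$
is nonnegative but is not a sum of squares of polynomials (Choi and Lam, 1977). Sums of squares of polynomials of degree at most two form a closed cone. So $P$ has positive distance from this cone in the uniform norm on $[-1,1]^4$.

Put $p(\theta)=P(a\cos\theta-t)$, with the cosine taken componentwise. Its lags lie in $\Lambda_4$, and $0\le p=O(1)$. By the definition of an $\varepsilon$-test, the affine function
$$\lambda(Z)=\langle p,\pi(Z)\rangle+\varepsilon\,p_0\,\pi(Z)_0$$
is nonnegative on $C$. Moreover, $\lambda(Z_x)=P(ax-t)+O(h+\varepsilon)$. Let $A$ be the corresponding matrix from Lemma 2, so that $\operatorname{tr}A=O(1)$, and put $F=\operatorname{tr}(AH)$.

Let $|v|_\infty\le1$. Then $|t+v-ax|_\infty\le4<2\pi-1$, so $\psi(t+v-ax)\ne0$ forces $|t+v-ax|_\infty<h$. Therefore
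$$\operatorname{tr}\big(AG(t+v)\big)=\big(P(v)+O(h+\varepsilon)\big)\,w(t+v).$$
With (8) and (9), this gives
$$F(t+v)=\omega(t)P(v)+O\big(R^4(h+\varepsilon)+R^5|v|^5\big).\tag{10}$$

On the other hand, $F(t+v)=\|V(v)\|_{\mathrm F}^2$ with $V(v)=W(t+v)A^{1/2}$. Let $V_2$ and $V_4$ be the Taylor polynomials of $V$ at $0$ of degrees two and four. By the choice of $t$, their coefficients have Frobenius norm $O(R^{31})$. The functions $F(t+v)$ and $\|V_4(v)\|_{\mathrm F}^2$ agree to fourth order at $0$. Their fifth derivatives on the unit cube are $O(R^9)$ and $O(R^{62})$, respectively. Hence
$$\|V_4(v)\|_{\mathrm F}^2=F(t+v)+O(R^{62}|v|^5).\tag{11}$$

Let $0<\gamma\le1$ and $\delta=\gamma R^{-62}$. Suppose that
$$R^4(h+\varepsilon)\le\gamma\delta^4 .\tag{12}$$
For $|v|_\infty\le\delta$, equations (10) and (11) give
$$\|V_4(v)\|_{\mathrm F}^2=\omega(t)P(v)+O(\gamma\delta^4).$$
In particular, $\|V_4(v)\|_{\mathrm F}=O(R^2\delta^2)$. Also $\|V_4(v)-V_2(v)\|_{\mathrm F}=O(R^{31}\delta^3)$. Replacing $V_4$ by $V_2$ thus changes the squared norm by $O(R^{33}\delta^5+R^{62}\delta^6)=O(\gamma\delta^4)$. Since $\omega(t)\ge2^{-9}$, we conclude that
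$$\sup_{|u|_\infty\le1}\left|\frac{\|V_2(\delta u)\|_{\mathrm F}^2}{\omega(t)\,\delta^4}-P(u)\right|=O(\gamma).$$
The quotient is a sum of squares of polynomials of degree at most two. This is impossible when $\gamma$ is a sufficiently small absolute constant.

For that $\gamma$, inequality (12) fails, so $h+\varepsilon>\gamma^5R^{-252}$. Finally, $R\le16dn^3\rho$. ∎

**Remark 2.** Polynomial growth is the true behavior. On the grid with all $N_j=N$, taking the values of the spectrum as unknowns gives an exact semidefinite test of order $2mN^d$. For fixed $m$, the least order is therefore $N^{\Theta(d)}$ once $d$ is large.

On the continuum, with $m=1$ and fixed $d$ and $\Lambda$, one can ask for a positive semidefinite Toeplitz extension to a window of side $n$. This test has order $O(n^d)$. By duality, its tolerance is $O(n^{-2})$ (Bach and Rudi, 2023), and in fact $O(n^{-4})$ (Zhao and Gan, 2026). Zhao and Gan also prove that the latter rate is sharp for this particular hierarchy. For $d\ge d_0$, Theorem 2 excludes superpolynomial convergence for *every* family of semidefinite tests.

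## 5 Examples

The correlation polytope is $\mathrm{COR}_d=\operatorname{conv}\{bb^\top:b\in\{0,1\}^d\}$. It is linearly isomorphic to the cut polytope of the complete graph on $d+1$ vertices (Deza and Laurent, 1997).

**Corollary 1.** *For large $d$, every convex semialgebraic set with affine image $\mathrm{COR}_d$ has size greater than $2^{d/10}$. In particular:*

1. *The least order of a semidefinite lift of $\mathrm{COR}_d$ lies between $2^{d/20}$ and $2^d$.*
2. *If $\mathrm{COR}_d$ is an affine image of an affine section of the hyperbolicity cone of a polynomial of degree $\rho$ in $D$ variables, then $\max\{D,\rho^2\}>2^{d/10}$.*

**Proof.** Choose a preimage $z_b$ of each $bb^\top$. Since $b_j=b_j^2$, the value $\phi_{a,t}(b)$ is an affine function of $bb^\top$. This function is nonnegative at the vertices, hence on $\mathrm{COR}_d$. Its pullback serves as $\lambda_{a,t}$ in Proposition 1.

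The upper bound in the first assertion comes from the simplex with $2^d$ vertices. For the second, a closed hyperbolicity cone is defined by the nonnegativity of the polynomial and its successive derivatives in the direction of hyperbolicity (Renegar, 2006). These degrees sum to at most $\rho^2$. ∎

Fiorini et al. (2015) exhibit $\mathrm{COR}_d$ as an affine image of a face of a traveling salesman polytope, and of a face of a stable set polytope, each on $O(d^2)$ vertices. Passing to a face is an affine section and does not increase size. So these polytopes on $n$ vertices require convex descriptions of size $2^{\Omega(\sqrt n)}$.

The obstruction also appears in dimension one when some lags are missing.

**Corollary 2.** *There are absolute constants $J$ and $c'>0$ with the following property. For infinitely many periods $N$, there is a set of $J$ lags for which every exact semidefinite test for scalar $N$-periodic processes has order at least $N^{c'}$.*

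**Proof.** For large $Y$, choose distinct primes $N_1,\dots,N_{d_0}\in[Y,2Y]$, and let $N$ be their product. By the Chinese remainder theorem, $\theta\mapsto(\theta N/N_j)_j$ identifies the $N$-point grid with $\mathbb T^{d_0}_{\mathbf N}$. The lag $k\in\Lambda_4$ corresponds to the integer $\sum_jk_jN/N_j$, and these integers are distinct when $Y>8$. The two feasible sets therefore coincide. Theorem 2 gives order at least $(c/d_0)Y^{cd_0}$, while $N\le(2Y)^{d_0}$. ∎

This contrasts with the logarithmic order available for consecutive lags (Fawzi et al., 2016).

## 6 Conclusions

The Toeplitz criterion has no small convex substitute in high dimension. Exact tests have exponential size, whichever polynomial conditions and auxiliary variables they use. Among semidefinite tests, working directly on the frequency grid is optimal up to a power. The same argument determines, up to the constant in the exponent, the size of semidefinite and hyperbolic descriptions of the cut polytope. None of these bounds depends on a complexity-theoretic assumption.

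The constants have not been optimized, and the value of $d_0$ obtained here is very large. In particular, we have not determined the least size of tests for boxes of lags when $d=2$ or $d=3$. Our bounds also concern exact or highly accurate tests, and do not improve the results of Lee et al. (2015) on constant-factor approximation. Both questions appear to need further ideas.

## References

Bach, F., and Rudi, A. (2023). Exponential convergence of sum-of-squares hierarchies for trigonometric polynomials. *SIAM J. Optim.* 33. arXiv:2211.04889.

Ben-Tal, A., and Nemirovski, A. (2001). On polyhedral approximations of the second-order cone. *Math. Oper. Res.* 26.

Briët, J., Dadush, D., and Pokutta, S. (2015). On the existence of 0/1 polytopes with high semidefinite extension complexity. *Math. Program.* 153.

Byrnes, C. I., Lindquist, A., Gusev, S. V., and Matveev, A. S. (1995). A complete parameterization of all positive rational extensions of a covariance sequence. *IEEE Trans. Automat. Control* 40.

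Choi, M.-D., and Lam, T.-Y. (1977). Extremal positive semidefinite forms. *Math. Ann.* 231.

Deza, M., and Laurent, M. (1997). *Geometry of Cuts and Metrics*. Springer.

Fawzi, H. (2021). The set of separable states has no finite semidefinite representation except in dimension 3×2. *Comm. Math. Phys.* 386.

Fawzi, H., Saunderson, J., and Parrilo, P. A. (2016). Sparse sums of squares on finite abelian groups and improved semidefinite lifts. *Math. Program.* 160.

Fiorini, S., Massar, S., Pokutta, S., Tiwary, H. R., and de Wolf, R. (2015). Exponential lower bounds for polytopes in combinatorial optimization. *J. ACM* 62.

Georgiou, T. T. (1987). Realization of power spectra from partial covariance sequences. *IEEE Trans. Acoust. Speech Signal Process.* 35.

Gouveia, J., Parrilo, P. A., and Thomas, R. R. (2013). Lifts of convex sets and cone factorizations. *Math. Oper. Res.* 38.

Grigoriev, D. (2001). Complexity of Positivstellensatz proofs for the knapsack. *Comput. Complexity* 10.

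Impagliazzo, R., and Naor, M. (1996). Efficient cryptographic schemes provably as secure as subset sum. *J. Cryptology* 9.

Kalman, R. E. (1982). Realization of covariance sequences. In *Toeplitz Centennial*. Birkhäuser.

Lang, S. W., and McClellan, J. H. (1982). Multidimensional MEM spectral estimation. *IEEE Trans. Acoust. Speech Signal Process.* 30.

Lee, J. R., Raghavendra, P., and Steurer, D. (2015). Lower bounds on the size of semidefinite programming relaxations. In *Proc. 47th ACM STOC*.

Peres, Y., and Schlag, W. (2000). Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions. *Duke Math. J.* 102.

Renegar, J. (2006). Hyperbolic programs, and their derivative relaxations. *Found. Comput. Math.* 6.

Ringh, A., Karlsson, J., and Lindquist, A. (2016). Multidimensional rational covariance extension with applications to spectral estimation and image compression. *SIAM J. Control Optim.* 54.

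Rudin, W. (1963). The extension problem for positive-definite functions. *Illinois J. Math.* 7.

Scheiderer, C. (2018). Spectrahedral shadows. *SIAM J. Appl. Algebra Geom.* 2.

Yomdin, Y., and Comte, G. (2004). *Tame Geometry with Application in Smooth Analysis*. Springer.

Zhao, Y., and Gan, T. (2026). Sharp degree bounds for Putinar certificates in terms of the positivity margin via analytic sums of squares. arXiv:2610.26976.

Zhu, B., Ferrante, A., Karlsson, J., and Zorzi, M. (2019). M²-spectral estimation: A relative entropy approach. arXiv:1908.09944.

## Appendix A. Proof of Lemma 2

Start with $B_x=Z_x\oplus1$. For real coefficients $c_x$, we claim that
$$\sum_xc_xB_x\succeq0\quad\Longrightarrow\quad\sum_xc_x\lambda(Z_x)\ge0 .\tag{13}$$
The last diagonal entry gives $\sum c_x\ge0$. If this sum is positive, then $\sum c_xZ_x/\sum c_x\in C$, and the claim follows. If it is zero, increase one coefficient by $\tau>0$ and let $\tau\to0$.

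Restrict the $B_x$ to the sum of their ranges, which has dimension $r\le\rho+1$. Their convex hull now contains a positive definite matrix. Let $\bar B$ maximize the determinant on this hull, and replace $B_x$ by $\bar B^{-1/2}B_x\bar B^{-1/2}$. Property (13) is preserved, and $I$ is now the maximizer. Differentiating $\det(I+\tau(B_x-I))$ at $\tau=0$ gives $\operatorname{tr}B_x\le r$.

By (13), applied to $c$ and to $-c$, the rule $\sum c_xB_x\mapsto\sum c_x\lambda(Z_x)$ defines a linear functional on the span of the $B_x$. It is nonnegative on positive semidefinite matrices, and its domain contains the interior point $I$ of $\mathbb S^r_+$. By Krein's extension theorem, it equals $\operatorname{tr}(A\,\cdot\,)$ for some $A\succeq0$. Its value $\operatorname{tr}A$ at $I$ is a convex combination of the $\lambda(Z_x)$. ∎

## Appendix B. Proof of Lemma 3

We bound derivatives by counting intervals of monotonicity, a standard device in tame geometry (Yomdin and Comte, 2004).

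Let $\Delta_i$ be the leading principal minors of $H$, with $\Delta_0=1$. For $j\ge i$, let $\Delta_{ij}$ be the minor with rows $1,\dots,i$ and columns $1,\dots,i-1,j$. The nontrivial entries of the Cholesky factor are
$$f=W_{ij}=\Delta_{ij}\,U^{-1/2},\qquad U=\Delta_{i-1}\Delta_i>0,$$
and $|f|\le\|H\|^{1/2}\le R^2$. By induction, $\partial^\alpha f=U_\alpha U^{-|\alpha|-1/2}$, where $U_\alpha$ is a trigonometric polynomial of degree at most $(1+2|\alpha|)R$ in each variable.

Let $g=\partial^\alpha f$ with $|\alpha|\le3$. On a circle parallel to the $l$-th axis, $\partial_lg$ either vanishes identically or has at most $18R$ zeros. On each arc of monotonicity, the integral of $|\partial_lg|$ over the set $\{|g|\le M\}$ is at most $2M$. By Fubini's theorem and Markov's inequality, for every $T>0$ the set
$$\big\{\,|g|\le R^2T^{|\alpha|},\ \ |\partial_lg|>R^2T^{|\alpha|+1}\big\}$$
has measure at most $36(2\pi)^3R/T$.

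There are $O(r^2)$ choices of $(f,\alpha,l)$. Taking $T$ to be a sufficiently large absolute multiple of $R^7$ makes the union of these sets have measure less than $1/(2R^4)$. Outside this union, induction on $|\alpha|$ gives $|\partial^\alpha f|\le R^2T^{|\alpha|}=O(R^{30})$ for all entries and all $|\alpha|\le4$. Passing from entries to the operator norm costs a factor of at most $r\le R$. ∎
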